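\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\newtheorem{cons}[thm]{Construction}
\newtheorem*{sassu}{Standing Assumptions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title[Quasi-isometries of planar RACGs and $3$-manifold groups]{On the quasi-isometry classification of planar right-angled Coxeter groups and $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

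\begin{abstract}
We classify right-angled Coxeter groups with planar nerves, and more generally all finitely generated $3$-manifold groups, up to quasi-isometry. We give conditions under which the classification is algorithmic or agrees with commensurability. We then prove that the quasi-isometry problem for closed $3$-manifold groups is undecidable.
\end{abstract}

\subjclass[2020]{20F65, 20F55, 20F10, 57K30}
\maketitle

\section{Introduction}

A finite flag complex $\Delta$ determines a \emph{right-angled Coxeter group} $G_\Delta$. It is generated by one involution for each vertex, and two generators commute when they span an edge. We call $\Delta$ the \emph{nerve} of the group. If $\Delta$ embeds in the $2$-sphere, then $G_\Delta$ is virtually a $3$-manifold group \cite{DO,Dr}.

Haulmark--Nguyen--Tran \cite{HNT} read the type of this manifold from $\Delta$. They sort the one-ended groups that are neither hyperbolic nor virtually $\Z^2$ into seven subtypes. In subtypes A.1--A.4 the manifold is Seifert, a graph manifold, hyperbolic of finite volume, or mixed. In subtypes B.1--B.3 it has boundary of higher genus. They classify subtypes A.1 and A.2 up to quasi-isometry, the latter by bisimilarity of two-colored trees (extending \cite{NT}). They reduce A.3 to commensurability and leave the other four subtypes open.

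We remove all restrictions on the planar nerve. Our arguments use only the manifold, so they apply to every finitely generated $3$-manifold group. It is enough to treat the following manifolds.

\begin{sassu} The compact, connected, orientable $3$-manifold $M$:
\begin{enumerate}
\item is irreducible, has incompressible (possibly empty) boundary, and has infinite fundamental group ($\pi_1M$ is one-ended);
\item is neither a closed geometric manifold nor an $I$-bundle over a closed surface.
\end{enumerate}
\end{sassu}

Indeed, by Papasoglu--Whyte \cite{PW}, two accessible groups with infinitely many ends are quasi-isometric exactly when their one-ended factors realize the same set of quasi-isometry types. The groups excluded by (2) form seven quasi-isometry classes, those of $\EE^2$, $\HH^2$, $\EE^3$, $\HH^3$, $\HH^2\times\R$, Nil and Sol. These classes contain no other $3$-manifold groups (see \cite[Theorem A]{BN1} and \cite[\S2]{HL}).

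\subsection{Quasi-isometry classification}
Cutting $M$ along its canonical tori and annuli gives an action of $\pi_1M$ on the \emph{decomposition tree} of $M$ (Construction~\ref{cons:tree}). A \emph{bisimulation} between two such trees is described by a finite list of rational matrices of size one or two. Each matrix compares an annulus or torus of one manifold with one of the other, and the list must satisfy a local condition at each piece (Definition~\ref{def:bisim}).

\begin{thm}\label{thm:main}
Let $M$ and $M'$ satisfy Standing Assumptions. Then $\pi_1M$ and $\pi_1M'$ are quasi-isometric if and only if their decomposition trees are bisimilar.
\end{thm}

For a planar flag complex $\Delta$ with $G_\Delta$ one-ended, let $M_\Delta$ be a compact orientable irreducible $3$-manifold whose fundamental group has finite index in $G_\Delta$.

\begin{cor}\label{cor:racg}
Let $\Delta$ and $\Delta'$ be planar flag complexes whose groups are one-ended and lie outside the seven classes above. Then $G_\Delta$ and $G_{\Delta'}$ are quasi-isometric if and only if the decomposition trees of $M_\Delta$ and $M_{\Delta'}$ are bisimilar.
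\end{cor}

Several cases of Theorem~\ref{thm:main} were known. Behrstock--Neumann treated graph manifolds in \cite{BN1}. In \cite{BN2} they treated manifolds with empty or toroidal boundary in which every component of the complement of the Seifert pieces contains a non-arithmetic piece. Cashen--Martin \cite{CM} reduced the problem for many splittings over two-ended groups, including the hyperbolic groups considered here, to a problem about vertex groups. For classes of right-angled Coxeter groups with such splittings see \cite{DT,Ed}. For Kleinian groups, a recent preprint of Ha\"issinsky--Luo \cite{HLuo} states a criterion in terms of limit sets, which we do not use (see Remark~\ref{rem:stretch}).

Theorem~\ref{thm:main} allows arbitrary arithmetic pieces, and it allows essential tori and annuli to occur together. We take the piece-by-piece construction of quasi-isometries from \cite{BN1,BN2} and the use of stretch factors from \cite{CM}. Densities of parallel lines, which we also need, appear in \cite{Ed}.

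\subsection{Commensurability and algorithms}
The \emph{rigid} vertices of the decomposition tree correspond to the hyperbolic pieces that have finite volume or totally geodesic boundary. Call such a vertex \emph{arithmetic} if its stabilizer is an arithmetic lattice. We say that $M$ is \emph{anchored} if every arithmetic vertex is joined to a non-arithmetic rigid vertex by a sequence of rigid vertices in which consecutive stabilizers have infinite intersection. The manifolds of \cite{BN2} are anchored, and so is every manifold without arithmetic pieces.

\begin{thm}\label{thm:comm}
Let $M$ satisfy Standing Assumptions. Suppose that $M$ is anchored and that its decomposition tree has no Seifert vertices and no surface vertices. Then every finitely generated group quasi-isometric to $\pi_1M$ is commensurable with $\pi_1M$.
\end{thm}

Behrstock--Neumann \cite{BN2} asked whether quasi-isometry implies commensurability for non-geometric manifolds whose pieces are all hyperbolic of finite volume and not all arithmetic. Theorem~\ref{thm:comm} answers this affirmatively. The case of a single rigid piece, which includes subtype B.1, goes back to \cite{Sch,Fr,BKM}. The proof is a common covering argument in the tradition of \cite{Le,SW,MSSW}.

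\begin{thm}\label{thm:algo}
Among triangulated manifolds satisfying Standing Assumptions, the pairs with quasi-isometric fundamental groups form a recursively enumerable set. There is an algorithm that decides whether $\pi_1M$ and $\pi_1M'$ are quasi-isometric whenever $M$ is anchored.
\end{thm}

A triangulation of $M_\Delta$ can be found from $\Delta$ by exhaustive search. Hence the quasi-isometry problem is decidable for the groups of Corollary~\ref{cor:racg} with $M_\Delta$ anchored. The hypothesis in Theorem~\ref{thm:algo} cannot be dropped.

\begin{thm}\label{thm:undec}
No algorithm decides, given two triangulated closed orientable irreducible $3$-manifolds, whether their fundamental groups are quasi-isometric.
\end{thm}

In contrast, the homeomorphism problem for these manifolds is decidable \cite{Ku}. Theorem~\ref{thm:undec} shows that the minimal labelled graphs of \cite{BN1,BN2} have no computable extension to the case left open there. It also explains why Theorem~\ref{thm:main} is stated with a finite relation and not with a normal form.

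The dual graphs of the manifolds in the proof of Theorem~\ref{thm:undec} have cycles, while a Coxeter group acts on a tree with a tree as quotient. We have not been able to settle the following.

\begin{prob}
Is quasi-isometry decidable among the groups $G_\Delta$ with $\Delta$ planar and $M_\Delta$ not anchored?
\end{prob}

\subsection{Outline of the paper}
Section~\ref{sec:prelim} defines decomposition trees and bisimilarity and collects the results that we quote. In Section~\ref{sec:inv} we show that quasi-isometries preserve decomposition trees. Theorem~\ref{thm:main} is proved in Section~\ref{sec:class}, and Theorems~\ref{thm:comm} and~\ref{thm:algo} in Section~\ref{sec:anch}. Section~\ref{sec:arith} contains an unanchored example with planar nerves and the proof of Theorem~\ref{thm:undec}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ and $M'$ satisfy Standing Assumptions, $G=\pi_1M$ and $G'=\pi_1M'$. Objects attached to $M'$ carry a prime.

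\subsection{Decomposition trees}
We use the characteristic submanifold theory of \cite{JS,Jo} together with geometrization. See \cite{CMc} for the version for pared manifolds.

\begin{cons}\label{cons:tree}
Step 1: Take regular neighborhoods of the boundary tori of $M$ and of the tori and Klein bottles of its geometric decomposition. Each complementary piece is atoroidal, or is Seifert fibered over a hyperbolic orbifold with boundary.

Step 2: Pare each atoroidal piece by its boundary tori, and cut it along the frontier annuli of its characteristic submanifold. This produces collars of tori, which we add to the neighborhoods of Step~1. The other parts are solid tori, $I$-bundles over surfaces of negative Euler characteristic, and acylindrical pared manifolds that are not $I$-bundles. We insert a solid torus between adjacent parts of the last two kinds. If a solid torus extends the $I$-bundle structures of all its neighbors, we merge it with them.

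Step 3: Lift the decomposition to $\wt M$. Consider a thickened plane $P$ adjacent to a lifted Seifert piece $Z$. If every other surface along which $P$ is attached is a strip parallel to the fibers of $Z$ (there may be none), we merge $P$ into $Z$. The tree $T$ dual to the resulting decomposition is the \emph{decomposition tree} of $M$.
\end{cons}

For a vertex or edge $x$ of $T$, let $X_x\subset\wt M$ be the corresponding subspace and let $G_x$ be its stabilizer. Let $E(v)$ be the set of oriented edges starting at $v$. An edge group is free abelian of \emph{rank} one or two. We put $V_e=G_e\otimes\Q$. An orbit map identifies $X_e$ coarsely with $V_e\otimes\R$, so we may speak of affine maps between edge spaces.

Each vertex $v$ has one of five \emph{types}.
\begin{enumerate}
\item \emph{Rigid.} The group $G_v$ is a geometrically finite Kleinian group. Its limit set $S_v$ is the sphere, or the complement of infinitely many disjoint open round disks. The edges at $v$ correspond bijectively to the parabolic points, and have the same stabilizers.
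\item \emph{Surface.} The group $G_v$ is the fundamental group of a compact hyperbolic surface with boundary. The edges at $v$ correspond bijectively to the boundary lines of its universal cover, which we call the \emph{base} of $v$. Let $S_v$ be the circle obtained from $\partial G_v$ by identifying the two ends of each boundary line.
\item \emph{Seifert.} The space $X_v$ is coarsely the product of a \emph{base} as in (2) with $\R$. The rank two edges at $v$ correspond to some of the boundary lines of the base. The rank one edge spaces are parallel to the fibers. We color $v$ \emph{white} if every boundary line corresponds to an edge, and \emph{black} otherwise. White vertices have no rank one edges.
\item \emph{Plane.} The group $G_v$ is virtually $\Z^2$. Each of the two sides of $X_v$ carries no edge, one edge of rank two, or a periodic family of parallel edges of rank one. If there are two Seifert neighbors, their fibers are not parallel.
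\item \emph{Line.} The group $G_v$ is infinite cyclic, and the valence of $v$ is finite and at least two. If it is two, then some neighbor of $v$ is rigid.
\end{enumerate}
A rank two edge joins a plane vertex to a rigid or Seifert vertex. A rank one edge joins a rigid or surface vertex to a line, plane or Seifert vertex.

For a plane or line vertex let $V_v$ be the rational span of a free abelian subgroup of finite index. Then $V_e\subset V_v$ for $e\in E(v)$. For a Seifert vertex let $V_v$ be the rational span of the fiber group. Then $V_v\subset V_e$ for $e\in E(v)$.

\subsection{Relatively hyperbolic structure}\label{sub:rh}
A \emph{block} is a component of the subforest of $T$ spanned by the plane and Seifert vertices. Its stabilizer is virtually $\Z^2$, a Seifert group or a graph manifold group. None of these is non-trivially relatively hyperbolic \cite{BDM}. Collapsing the blocks gives a bipartite tree $\overline T$. We call its rigid and surface vertices \emph{non-elementary}, and its blocks and line vertices \emph{elementary}.

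Suppose that $\overline T$ is not a point. By Dahmani's combination theorem \cite{Dah}, $G$ is hyperbolic relative to the block stabilizers. The Bowditch boundary $\partial G$ is connected, and its cut points are parabolic \cite{Bow1,Bow2}. The vertex groups of $\overline T$ are relatively quasiconvex. Let $\Lambda_x\subset\partial G$ denote the limit set of $G_x$. If $x$ is a line vertex we call $\Lambda_x$ a \emph{line pair}; it consists of two non-parabolic points. The description of $\partial G$ in \cite{Dah,HH} gives the following facts.
\begin{itemize}
\item[(F1)] Each edge $e$ of $\overline T$ writes $\partial G$ as a union of two closed \emph{halves} with intersection $\Lambda_e$.
\item[(F2)] If two distinct points do not lie in a common $\Lambda_v$ with $v$ non-elementary, then for some $e$ they lie outside $\Lambda_e$ and in opposite halves.
\item[(F3)] For $v$ non-elementary, collapsing the far half of each $e\in E(v)$ to a point defines a quotient map $\pi_v\colon\partial G\to S_v$.
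\end{itemize}

A quasi-isometry $G\to G'$ matches peripheral cosets up to uniformly bounded distance \cite[Theorem 4.1]{BDM}. Any quasi-isometry of relatively hyperbolic groups with this property extends to the cusped spaces, and so induces a quasi-M\"obius homeomorphism of Bowditch boundaries. The cusped space of a geometrically finite Kleinian group is equivariantly quasi-isometric to the convex hull of its limit set. For these two statements see \cite{Gr,HeH} and \cite[\S3]{HL}.

\subsection{Quasi-isometries and covers of the pieces}

\begin{thm}[Kapovich--Leeb \cite{KL}]\label{thm:KL}
A quasi-isometry between the spaces of two blocks that contain Seifert vertices matches the Seifert vertex spaces, and the planes between them, up to uniformly bounded distance. On each Seifert vertex space it coarsely preserves the fibers and induces a quasi-isometry of bases, with uniform constants.
\end{thm}

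\begin{thm}[Schwartz \cite{Sch}, Bonk--Kleiner--Merenkov \cite{BKM}]\label{thm:rigid}
Let $v$ and $v'$ be rigid vertices. A quasi-isometry $X_v\to X_{v'}$ that matches the edge spaces up to uniformly bounded distance agrees, up to bounded distance, with an isometry of $\HH^3$. This isometry takes $S_v$ to $S_{v'}$ and matches the parabolic points.
\end{thm}

For lattices this is proved in \cite{Sch}. Otherwise $S_v$ has measure zero by Ahlfors' theorem. The quasi-M\"obius map $S_v\to S_{v'}$ from Subsection~\ref{sub:rh} is then M\"obius by \cite[Theorem 1.1]{BKM}.

\begin{thm}[Wise {\cite[Theorem 15.6]{Wi}}; see also {\cite[\S5.1]{HL}}]\label{thm:wise}
Let $K$ be the fundamental group of a finite volume hyperbolic $3$-manifold with possibly empty totally geodesic boundary. Let $P_1,\dots,P_n$ represent its conjugacy classes of maximal parabolic subgroups. There are finite index subgroups $P_i^0\le P_i$ such that, for all finite index subgroups $P_i'\le P_i^0$, some finite index normal subgroup $H\le K$ satisfies $H\cap P_i=P_i'$ for every $i$.
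\end{thm}

The case with boundary follows from the case without boundary by doubling.

\begin{thm}[Whyte \cite{Wh}]\label{thm:whyte}
A quasi-isometry between non-amenable uniformly discrete spaces of bounded geometry is at bounded distance from a bijection.
\end{thm}

\subsection{Bisimilarity}
An \emph{arrow} from $T$ to $T'$ is a triple $(e,e',A)$, where $e$ and $e'$ are oriented edges and $A\colon V_e\to V_{e'}$ is an isomorphism. The group $G\times G'$ acts on arrows. An arrow is \emph{reversed} by reversing both edges. A set of arrows from $E(v)$ to $E(v')$ is \emph{full} if every edge of $E(v)$ and of $E(v')$ occurs in it.

At a surface vertex, an orientation of the base orients each $V_e$. At a white Seifert vertex it orients each $V_e/V_v$. Once both bases are oriented, we call an arrow \emph{positive} if it respects these orientations.

\begin{defn}\label{def:bisim}
A \emph{bisimulation} is a non-empty set $\RR$ of arrows that is closed under reversal, is a union of finitely many $G\times G'$-orbits, and has the following property. For each $(e,e',A)\in\RR$, the initial vertices $v$ and $v'$ have the same type, and:
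\begin{itemize}
\item[(B1)] If they are rigid, plane or line vertices, there is an isomorphism $\theta$ between finite index subgroups of $G_v$ and $G'_{v'}$, and a $\theta$-equivariant bijection $\sigma\colon E(v)\to E(v')$, such that $(d,\sigma d,\theta_d)\in\RR$ for all $d\in E(v)$. Here $\theta_d$ is the linear map induced by $\theta$. Moreover $\theta_e=A$ and $\sigma e=e'$. The last equation is not required when $v$ is a plane vertex and $e$ has rank one.
\item[(B2)] If they are surface vertices, orient the bases so that $(e,e',A)$ is positive. Then the positive arrows of $\RR$ from $E(v)$ to $E(v')$ form a full set.
\item[(B3)] If they are Seifert vertices, they have the same color and $A$ restricts to an isomorphism $\lambda\colon V_v\to V_{v'}$. The arrows of $\RR$ from $E(v)$ to $E(v')$ that restrict to $\lambda$ form a full set. If the color is white, the positive ones among them already form a full set, with orientations chosen as in (B2).
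\end{itemize}
The trees $T$ and $T'$ are \emph{bisimilar} if a bisimulation exists.
\end{defn}

\section{Bowditch boundaries and invariance of the decomposition}\label{sec:inv}

In this section we recover $T$ from the coarse geometry of $G$. Closely related statements appear in \cite{HH} and \cite[\S4]{HL}. We give a direct proof for our tree.

\begin{lem}\label{lem:pair}
Suppose that $\overline T$ is not a point. Two non-parabolic points $x,y\in\partial G$ form a line pair if and only if $\{x,y\}$ separates $\partial G$ and no set of at most two other points separates $x$ from $y$.
\end{lem}

\begin{proof}
Every half $H$ is connected, and if $\Lambda_e=\{a,b\}$ then $H-\{a\}$ is connected too. Otherwise $\partial G$ would be disconnected or would have a non-parabolic cut point. Hence $\pi_v$ has connected fibers, and preimages of connected sets under $\pi_v$ are connected.

If $v$ is rigid, no two points separate $S_v$. Indeed, at most one complementary disk has both points on its boundary. Take a path in the sphere that avoids the two points and this disk, and push it to the boundaries of the other disks that it meets.

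Suppose that $x$ and $y$ have the two stated properties. By (F2) they lie in some $\Lambda_v$ with $v$ non-elementary. If $\pi_v(x)=\pi_v(y)$ they form a line pair, so assume not. If $v$ is a surface vertex, choose two points of the circle $S_v$ that have one-point preimages and separate $\pi_v(x)$ from $\pi_v(y)$. Their preimages separate $x$ from $y$, a contradiction.

If $v$ is rigid, then $Y=\pi_v^{-1}(S_v-\{\pi_v(x),\pi_v(y)\})$ is connected. The fiber containing $x$ is $\{x\}$ or a half $H$ with $\Lambda_e=\{x,x_1\}$. In the second case $H-\{x\}$ is connected and contains $x_1$. The point $x_1$ lies in the closure of $Y$, being a limit of a $G_e$-orbit in $\Lambda_v$. The same applies to $y$. So $\{x,y\}$ does not separate, again a contradiction.

Conversely, let $\{x,y\}=\Lambda_u$ for a line vertex $u$. This pair separates by (F1). It suffices to find three connected sets that contain $x$ and $y$ and are otherwise disjoint. If $u$ has valence at least three, use three halves. Otherwise $u$ has a rigid neighbor $v$, and $\pi_v(x)$ is a rank one parabolic point of $S_v$. Two boundary circles of $S_v$ are tangent there. Remove the point of tangency from each and take preimages. We get two disjoint connected sets. They are invariant under the edge group, so they accumulate at $x$ and $y$. The half on the other side of $u$ is the third set.
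\end{proof}

\begin{prop}\label{prop:inv}
A quasi-isometry $f\colon\wt M\to\wt M'$ induces a type-preserving isomorphism $f_*\colon T\to T'$ such that $f(X_x)$ is at uniformly bounded Hausdorff distance from $X_{f_*x}$ for every vertex and edge $x$.
\end{prop}

\begin{proof}
The tree $\overline T$ is a point exactly when $G$ is not non-trivially relatively hyperbolic, and this property is a quasi-isometry invariant \cite{BDM}. In that case we use Theorem~\ref{thm:KL}. Otherwise $f$ induces a homeomorphism $\partial G\to\partial G'$ that preserves parabolic points. By Lemma~\ref{lem:pair} it preserves line pairs.

Call a point \emph{ordinary} if it is neither parabolic nor in a line pair. Two ordinary points lie in a common $\Lambda_v$ if and only if no parabolic point or line pair separates them. One direction is (F2). For the other, $\pi_v$ sends a parabolic point or line pair to one point, and $S_v$ has no cut point. Ordinary points are dense in $\Lambda_v$, so the homeomorphism matches the sets $\Lambda_v$.

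By the proof of Lemma~\ref{lem:pair}, $v$ is a surface vertex exactly when two ordinary points of $\Lambda_v$ separate $\partial G$. An elementary vertex $u$ is adjacent to $v$ exactly when $\Lambda_u\subset\Lambda_v$. We obtain a type-preserving isomorphism $\overline T\to\overline T'$.

For a line vertex or non-elementary vertex $v$, the space $X_v$ is coarsely the set of group elements that lie near a geodesic of the cusped space with both ends in $\Lambda_v$. Edge spaces are coarse intersections of adjacent vertex spaces. This gives the distance estimate on $\overline T$.

It remains to look inside a block with Seifert vertices. Theorem~\ref{thm:KL} handles those vertices and the planes between them. Let $e$ be an edge leaving the block. If $X_e$ is parallel to the fibers of a Seifert vertex of the block, that vertex is unique and $e$ is incident to it. Otherwise $X_e$ lies in a bounded neighborhood of a unique Seifert vertex space of the block. The fibers passing near $X_e$ then coarsely fill the plane to which $e$ is attached. Every remaining plane vertex of the block arises in this way, by Step~3 of Construction~\ref{cons:tree}. These descriptions are preserved by $f$.
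\end{proof}

\section{Quasi-isometry classification}\label{sec:class}

This section is devoted to Theorem~\ref{thm:main}. We first extract a bisimulation from a quasi-isometry. We then show that an arrow of a bisimulation can be extended across a vertex space.

\subsection{From quasi-isometries to bisimulations}
Fix invariant families of disjoint horoballs at the parabolic points of all rigid vertices. An isometry that takes one parabolic point to another induces a similarity between the two chosen horospheres. We call its ratio the \emph{stretch} at that point.

\begin{lem}\label{lem:finite}
Let $v$ and $v'$ be rigid, let $\mathcal O$ be a $G_v$-orbit of parabolic points, and let $K\ge1$. The isometries of $\HH^3$ that take each point of $\mathcal O$ to a parabolic point of $G'_{v'}$, with stretch in $[1/K,K]$, form finitely many cosets $G'_{v'}\varphi$.
\end{lem}

\begin{proof}
Fix three points of $\mathcal O$ and a point $x$ on the geodesic joining two of them. Then $\varphi(x)$ lies in the convex hull of $S_{v'}$, within bounded distance of the horoballs at the three image points. It is therefore within bounded distance of the part of the hull outside all horoballs, on which $G'_{v'}$ acts cocompactly. The horoballs are locally finite, so there are finitely many image triples modulo $G'_{v'}$. A triple determines $\varphi$ up to two choices.
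\end{proof}

\begin{prop}\label{prop:nec}
If $G$ and $G'$ are quasi-isometric, then $T$ and $T'$ are bisimilar.
\end{prop}

\begin{proof}
Let $f$ be a quasi-isometry and write $x'=f_*x$.

\emph{Rigid vertices.} Theorem~\ref{thm:rigid} gives an isometry $\varphi_v$ at each rigid vertex. On each incident edge space, $f$ is at bounded distance from the affine map induced by $\varphi_v$. The stretches of all the $\varphi_v$ are therefore uniformly bounded above and below. By Lemma~\ref{lem:finite}, the $\varphi_v$ lie in finitely many $G\times G'$-orbits. The lemma also shows that there are finitely many cosets $G'_{v'}\varphi_vg$ with $g\in G_v$, and likewise for $\varphi_v^{-1}$. Hence $\varphi_v$ conjugates a finite index subgroup of $G_v$ onto a finite index subgroup of $G'_{v'}$.

\emph{Directions.} A \emph{direction} is a commensurability class $c$ of cyclic subgroups that contains a rank one edge group or a Seifert fiber group. Let $V_c$ be its rational span. Conjugate powers of an element of $G$ have equal exponents up to sign \cite{JS}, so we can give the lines $V_c$ norms in a $G$-invariant way. The map $f$ matches directions and induces quasi-isometries $f_c\colon V_c\otimes\R\to V_{c'}\otimes\R$.

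Suppose that a plane vertex $p$ has rank one edges of direction $c$. Their edge spaces project to a periodic multiset in $(V_p/V_c)\otimes\R$, of some density $\delta$. The map $f$ induces a coarsely monotone map of these quotient lines, and $f_*$ is a bijection of the multisets. Counting the points in an interval shows that the induced map is
\begin{equation}\label{eq:density}
t\longmapsto\pm(\delta/\delta')\,t+O(1).
\end{equation}

It follows that $f_c$ is at bounded distance from a rational linear map in each of two cases:
\begin{itemize}
\item[(a)] $c$ is represented in an edge group at a rigid vertex;
\item[(b)] $c$ is represented in a plane group whose vertex has rank one edges of another direction.
\end{itemize}
The norms of these linear maps form a finite set. In these cases let $\lambda_c$ be the linear map. In all other cases let $\lambda_c$ be a rational linear map with the same orientation behavior as $f_c$, taken from one pair $\pm\lambda$ fixed for each $G\times G'$-orbit of pairs $(c,c')$.

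\emph{Planes.} For a plane vertex $p$ we define $B_p\colon V_p\to V_{p'}$. If a rank two edge joins $p$ to a rigid vertex, let $B_p$ be the linear part of $f$. Otherwise the rank one edges and Seifert neighbors of $p$ determine one or two directions. If there are two, put $B_p=\lambda_{c_1}\oplus\lambda_{c_2}$. If there is only one, then $p$ has only rank one edges. In that case fix invariant complements to $V_c$ in $V_p$ and to $V_{c'}$ in $V_{p'}$. Let $B_p$ be $\lambda_c$ on $V_c$ and the linear part of \eqref{eq:density} between the complements. In every case $B_p$ restricts to $\lambda_c$ on the directions at $p$, and induces the linear parts of the maps \eqref{eq:density}.

\emph{The bisimulation.} For a rank one edge $e$ of direction $c$ put $A_e=\lambda_c$. For a rank two edge at a plane vertex $p$ put $A_e=B_p$. Let $\RR$ consist of all translates of the arrows $(e,e',A_e)$. It has finitely many orbits. Condition (B1) is clear at rigid and line vertices.

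At a plane vertex let $\theta$ be the restriction of $B_p$ to a small enough subgroup of finite index, and let $\sigma=f_*$ on rank two edges. Consider the rank one edges of a direction $c$, and choose $\tau$ in the domain of $\theta$ transverse to $c$. By \eqref{eq:density}, the numbers of $\langle\tau\rangle$-orbits of these edges and of $\langle\theta\tau\rangle$-orbits of their images agree. A strip of width $N\tau$ contains $N+O(1)$ edges from each orbit, and their images include $N+O(1)$ edges from each target orbit. Letting $N\to\infty$ verifies Hall's condition. So there is a bijection of orbits in which each matched pair contains some pair $(d,d')$. Lift it equivariantly to define $\sigma$. Translations act trivially on $V_p$, so $(d,\sigma d,\theta_d)\in\RR$ for all $d$.

At a surface or Seifert vertex, $f$ induces a quasi-isometry of bases that matches the boundary lines corresponding to edges. In the Gromov boundary of the base, identify the two ends of each such line. The result is a circle if all boundary lines correspond to edges, and is disconnected otherwise. Hence $f_*$ preserves colors. In the first case the induced homeomorphism of circles preserves or reverses orientation, so the arrows $(e,e',A_e)$ with $e\in E(v)$ all have the same sign. This gives (B2) and (B3).
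\end{proof}

\subsection{From bisimulations to quasi-isometries}
The next lemma is a version of the extension theorem for fattened trees of Behrstock--Neumann \cite{BN1}; compare \cite{BN2,CM}. We include a proof of the form that we need.

\begin{lem}\label{lem:surface}
Let $\Sigma$ and $\Sigma'$ be compact oriented hyperbolic surfaces with non-empty geodesic boundary. Consider finitely many triples $(c,c',a)$, with $c$ and $c'$ boundary components and $a>0$, in which every boundary component occurs. Then there are a quasi-isometry $h\colon\wt\Sigma\to\wt\Sigma'$ and a bijection $\sigma$ of boundary lines with the following property. For each line $L$ there is a triple $(c,c',a)$ such that $L$ covers $c$, $\sigma L$ covers $c'$, and $h|_L$ is uniformly close to an orientation-preserving similarity $h_L\colon L\to\sigma L$ of ratio $a$. One pair $(L,\sigma L)$ and its triple may be prescribed.
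\end{lem}

\begin{proof}
Cut both surfaces into right-angled hexagons, and call the lifts of the cutting arcs \emph{seams}. The boundary lines are cyclically ordered. For distinct lines $L$ and $K$, let $L^K\in L$ be the foot of their common perpendicular. By cocompactness there is $d_0$ such that, strictly beyond any seam and on either side, every boundary component has a lift within $d_0$ of both ends of the seam.

We build $\sigma$ as an increasing union of finite order-preserving bijections, choosing $h_L$ when $L$ is added. For consecutive lines $L,K$ in the domain, taken in either order, we maintain
\begin{equation}\label{eq:gap}
d(L,K)\le d_0,\qquad d(\sigma L,\sigma K)\le d_0,\qquad d\bigl(h_L(L^K),(\sigma L)^{\sigma K}\bigr)\le E,
\end{equation}
where $E$ is fixed below. Start with the prescribed pair and one nearby pair that lies over a triple, using similarities that match the feet.

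We now refine the gap between consecutive lines $L$ and $K$. Take $x\in L$ and $y\in K$ at distance $D$ beyond the feet, on the side of the gap. Here $D=D(E)$ is so large that $x$, $y$, $h_L(x)$ and $h_K(y)$ all lie several hexagons beyond the corresponding feet. Let $P$ be the union of the hexagons that meet the path from $x$ through $L^K$ and $K^L$ to $y$. The lines of the gap that touch $P$ form a chain $L,L_1,\dots,L_n,K$ joined by successive seams. The feet $L^{L_1}$ and $K^{L_n}$ are near $x$ and $y$, and each $L_i$ touches boundedly many hexagons of $P$. These bounds do not depend on $D$ or $E$.

Attaching a zigzag strip of hexagons to $P$ between $L_1$ and $L_2$ increases $n$ by any desired amount and keeps such bounds. So the same construction in $\wt\Sigma'$, applied to $h_L(x)$ and $h_K(y)$, may be assumed to give a chain $\sigma L,L'_1,\dots,L'_n,\sigma K$ of the same length. This length is bounded in terms of $E$.

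Using the choice of $d_0$, insert a line $K_i$ after each $L_i$ and a line $K_i'$ before each $L_i'$, so that $(L_i,K_i')$ and $(K_i,L_i')$ lie over triples. Put $\sigma L_i=K_i'$ and $\sigma K_i=L_i'$. On each new line choose the similarity that matches one of its two feet. The two feet on a new line are a bounded distance apart, and the new feet on the four old lines are near $x$, $y$ and their images. Thus \eqref{eq:gap} holds for the new gaps with a constant $E_0$ that is independent of $E$. We take $E=E_0$.

Refine all gaps repeatedly. The perpendiculars used along the way cut $\wt\Sigma$ and $\wt\Sigma'$ into polygons of bounded diameter, with the same dual tree. This defines $h$. The feet on a line $L$ are boundedly spaced and satisfy \eqref{eq:gap}, so $h|_L$ is uniformly close to $h_L$.
\end{proof}

\begin{lem}\label{lem:extend}
Let $\RR$ be a bisimulation, and let $(e,e',A)\in\RR$ have initial vertices $v$ and $v'$. There are a quasi-isometry $X_v\to X_{v'}$ and a bijection $\sigma\colon E(v)\to E(v')$ with the following properties. On each $X_d$ with $d\in E(v)$, the quasi-isometry is uniformly close to an affine map onto $X_{\sigma d}$. Its linear part $A_d$ satisfies $(d,\sigma d,A_d)\in\RR$. Finally $(\sigma e,A_e)=(e',A)$.
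\end{lem}

\begin{proof}
In case (B1) use the quasi-isometry induced by $\theta$. The only problem arises when $v$ is a plane vertex and $\sigma e\ne e'$. Let $d=\sigma^{-1}e'$. Choose $\tau$ in the domain of $\theta$, transverse to $V_e$, with $d\notin\langle\tau\rangle e$. Redefine $\sigma$ by
\[
e\mapsto e',\qquad \tau^ke\mapsto\sigma(\tau^{k-1}e)\ \ (k\ge1),\qquad \tau^kd\mapsto\sigma(\tau^{k+1}d)\ \ (k\ge0).
\]
This is again a bijection. It moves edge spaces a bounded amount, and it uses only arrows of $\RR$.

In case (B2) apply Lemma~\ref{lem:surface} to orientable covers of the two surfaces.

In case (B3) pass to subgroups $F\times\Z$ and $F'\times\Z$ of finite index, where $F=\pi_1\Sigma$ and $F'=\pi_1\Sigma'$ for orientable surfaces $\Sigma$ and $\Sigma'$. Then $X_v$ is coarsely $\wt\Sigma\times\R$. Consider the full set of arrows given by (B3). Its rank two arrows have the form $(s,t)\mapsto(as,bs+\lambda t)$. They give finitely many triples $(c,c',a)$, and for each triple we fix a value of $b$. If $e$ has rank two, we use the value given by $A$ for its triple. We need a map $h$ of bases as in Lemma~\ref{lem:surface}, with slope $a$ on the lines that correspond to edges. If $v$ is white, all $a$ are positive and the lemma applies.

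If $v$ is black, some boundary component of $\Sigma$ corresponds to no edge. The components that do correspond to edges then represent part of a free basis of $F$. Inverting any of these basis elements gives a quasi-isometry of $\wt\Sigma$ that permutes the corresponding lines with slopes $\pm1$. Pass to finite covers with at least two components over each original one. On each side, invert some but not all of the components over each original component that corresponds to an edge. Now every such component occurs in a triple with positive slope, and we can arrange that the prescribed triple is one of them. Pair the components without edges with each other, using $a=1$. Lemma~\ref{lem:surface}, composed with the two inversions, gives $h$.

Each line $L$ that corresponds to an edge now has a number $b_L$; put $b_L=0$ for the other lines. We claim that there is a coarsely Lipschitz function $u\colon\wt\Sigma\to\R$ that is uniformly close to an affine function of slope $b_L$ on each $L$. Root the tree dual to the hexagons. Each of its edges runs along two boundary lines, and we assign it to one that is closest to the root. Every line receives all but at most two of the edges along it. Define the increment of $u$ on each edge as its line requires. This proves the claim. The map
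\[
(x,t)\longmapsto\bigl(h(x),\lambda t+u(x)\bigr)
\]
is a quasi-isometry with the required behavior on rank two edges.

The rank one edges form finitely many free $F$-orbits, which we regard as nets in $\wt\Sigma$. Split each orbit, on both sides, into one subnet for each orbit to which it is related by our full set. If $e$ has rank one, delete $e$ and $e'$ and match them. Theorem~\ref{thm:whyte} gives bijections between corresponding subnets at bounded distance from $h$. These complete $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One direction is Proposition~\ref{prop:nec}. Conversely, let $\RR$ be a bisimulation. Apply Lemma~\ref{lem:extend} to one arrow from each orbit, and translate the resulting maps by $G\times G'$. We obtain a family of vertex maps with uniform constants.

Start with one of them and work outward in $T$. Suppose that the map is defined on $X_v$, and that $d$ joins $v$ to a new vertex $w$. On $X_d$ the map is close to an affine map whose arrow $(d,d',A)$ lies in $\RR$. The reversed arrow provides a map of $X_w$ with the same linear part on $X_d$. The group $G'_{d'}$ acts cocompactly on $X_{d'}$ by translations. After composing the new map with one of its elements, the two maps agree on $X_d$ up to a uniform error.

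This process yields an isomorphism $T\to T'$ and uniform quasi-isometries of vertex spaces that coarsely agree on edge spaces. Their union is coarsely Lipschitz, and so is the union of their coarse inverses. Hence it is a quasi-isometry $\wt M\to\wt M'$.
\end{proof}

\begin{rem}\label{rem:stretch}
The linear maps on rank one edges carry real information, as Cashen--Martin \cite{CM} observed. Let $N_1$ and $N_2$ be incommensurable rigid pieces, each pared by a single annulus. Let $N_2'$ be a cover of $N_2$ of degree $k>1$ in which the annulus has connected preimage. The groups of $N_1\cup N_2$ and $N_1\cup N_2'$ are not quasi-isometric, since an arrow would be $\pm1$ on one side of the annulus and $\pm1/k$ on the other. Their boundaries are homeomorphic by \cite{CM}. The criterion stated in \cite{HLuo} contains no such datum, and we have not been able to reconcile it with this example.
\end{rem}

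\section{Anchored manifolds}\label{sec:anch}

In this section we prove Theorems~\ref{thm:algo} and~\ref{thm:comm}. For a rigid vertex $v$, let $\Theta_v$ be the group of isometries of $\HH^3$ induced by the quasi-isometries of $\wt M$ that fix $v$. The following lemma extends an argument of \cite[\S4]{BN2}.

\begin{lem}\label{lem:stiff}
If $M$ is anchored, then $G_v$ has finite index in $\Theta_v$ for every rigid vertex $v$.
\end{lem}

\begin{proof}
If $G_v$ is a non-arithmetic lattice, this follows from Margulis' theorem on commensurators. If $G_v$ is not a lattice, then $\Theta_v$ is Zariski dense and preserves the proper closed subset $S_v$ of the sphere. It is therefore discrete. It acts on the boundary planes of the convex hull, whose quotient by $G_v$ has finite area, so the index is finite.

Now suppose that the lemma holds for $w$ and that $G_v\cap G_w$ contains an element $z\neq1$, where $v\ne w$ is rigid. Then $z$ lies in edge groups at both vertices. The isometries induced at $w$ by all quasi-isometries of $\wt M$ are finite in number modulo $G$. So the factor by which a quasi-isometry stretches $\langle z\rangle$ is bounded above and below, independently of the quasi-isometry. Hence the stretch of $\Theta_v$ at the fixed point of $z$ is bounded above and below. Since $G_v\le\Theta_v$, the same holds on the whole $G_v$-orbit of that point. Lemma~\ref{lem:finite} gives the statement for $v$.
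\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
The decomposition can be computed from a triangulation \cite{Mat}. For each $N$ we can list the isometries between covers of degree at most $N$ of the rigid pieces of $M$ and $M'$. To do so, double along the geodesic boundary and compute the isometries between finite volume hyperbolic manifolds \cite{Ku}.

From this list and the densities, the proof of Proposition~\ref{prop:nec} produces an explicit finite set of orbits of arrows. It contains the bisimulation of every quasi-isometry whose $\varphi_v$ are all on the list. We test each subset against Definition~\ref{def:bisim}. At rigid vertices we use only the list. At a plane vertex the arrows leave finitely many choices for the linear map of $\theta$, unless all edges are parallel and of rank one. In that case \eqref{eq:density} fixes the transverse factor, and the remaining shear plays no role. Finding $\sigma$ is then a finite matching problem. The other conditions are checked by inspection.

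By Theorem~\ref{thm:main}, the groups are quasi-isometric exactly when this test succeeds for some $N$. This proves the first statement.

If $M$ is anchored, then $G_v$ and $\varphi_v^{-1}G'_{v'}\varphi_v$ both have finite index in the discrete group $\Theta_v$. A cusped hyperbolic $3$-orbifold has volume greater than $1/24$ \cite{Mey}, and a hyperbolic $2$-orbifold has area at least $\pi/42$. So both indices are bounded in terms of the volumes of the pieces, or of the areas of their geodesic boundaries. This gives a computable value of $N$ that suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
By Ha\"issinsky--Lecuire \cite{HL}, a group quasi-isometric to $G$ is virtually the group $G'$ of a compact $3$-manifold $M'$. We may assume that $M'$ satisfies Standing Assumptions. Let $\mathcal G$ be the groupoid of all quasi-isometries among $\wt M$ and $\wt M'$. It acts on $T\sqcup T'$, and we call members of one orbit \emph{equivalent}. We write $G_x$ for stabilizers in either tree.

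Every edge joins a rigid vertex to a plane or line vertex. So each element of $\mathcal G$ has a linear part on every edge. Let $J(e,e')$ be the set of linear parts $V_e\to V_{e'}$ that occur. It is finite by Lemma~\ref{lem:stiff}. At plane and line vertices, the maps $B_p$ and $\lambda_c$ of Proposition~\ref{prop:nec} are now compatible with composition, and there are finitely many for each pair of vertices.

\emph{Common vertex groups.} Choose $\mathcal G$-invariant lattices $H_x\le G_x$ at the plane and line vertices, and put $H_e=H_x\cap V_e$ for $e\in E(x)$. We are free to multiply them all by a common integer. At a rigid vertex $v$, let $K_v$ be the intersection of the finitely many groups $\varphi^{-1}G_w\varphi$, where $\varphi$ is induced by an element of $\mathcal G$ taking $v$ to $w$. It is a normal subgroup of finite index in $\Theta_v$. Apply Theorem~\ref{thm:wise} to $K_v$, and intersect the $\Theta_v$-conjugates of the resulting subgroup. If the common integer is divisible enough, we obtain $\mathcal G$-invariant finite index subgroups $H_v\le G_v$ with $H_v\cap G_e=H_e$ for all $e\in E(v)$. Write $n_x=[G_x:H_x]$ for every vertex and edge $x$.

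\emph{Local isomorphisms.} For equivalent vertices $x$ and $x'$ we define a finite set $I(x,x')$. If they are rigid, it consists of the isometries induced by $\mathcal G$, modulo $H_{x'}$. Otherwise it consists of the pairs $(B,\sigma)$, where $B\colon V_x\to V_{x'}$ is induced by $\mathcal G$ and $\sigma\colon E(x)/H_x\to E(x')/H_{x'}$ is a bijection with $B|_{V_d}\in J(d,\sigma d)$ for all $d$. These sets form a groupoid.

Every element of $J(d,d')$, with $d\in E(x)$ and $d'\in E(x')$, is realized in $I(x,x')$. This is clear for rigid vertices. Otherwise the proof of Proposition~\ref{prop:nec} gives some $\sigma$ for the relevant $B$. We can exchange its values at $d$ and $\sigma^{-1}d'$, because the sets $J$ are closed under composition and inversion. Consequently, for fixed $d$, the pair (image of $d$, linear part) is equidistributed over its possible values as we range over $I(x,x')$.

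\emph{Gluing.} Take representatives $x$ and $x'$ of the vertex orbits of $T$ and $T'$. An element $\varphi\in I(x,x')$ identifies the groups of the covers $X_x/H_x$ and $X_{x'}/H_{x'}$ of two pieces, and matches their frontier components. Label each frontier component by the $G\times G'$-orbit of its arrow. For a vertex or edge $x$ of $T$ put $m(x)=\sum 1/n_y$, summed over the $G$-orbits of elements $y$ of $T$ equivalent to $x$. Give $\varphi$ the weight
\[
\bigl(m(x)\,n_x\,n_{x'}\,|I(x,x')|\bigr)^{-1}.
\]

Fix a label $(e,e',A)$ with $e\in E(x)$ and $e'\in E(x')$. Let $k$ be the number of $H_x$-orbits of edges at $x$ that are equivalent to $e$. Counting edges gives $k\,m(x)=m(e)$. The orbit $G_xe$ contains $n_x/n_e$ orbits of $H_x$, and similarly for $e'$. By equidistribution, the frontier components with this label have total weight
\[
\frac{1}{m(x)\,n_x\,n_{x'}}\cdot\frac{n_x}{n_e}\cdot\frac{n_{x'}}{n_{e'}}\cdot\frac{1}{k\,|J(e,e')|}=\frac{1}{m(e)\,n_e\,n_{e'}\,|J(e,e')|}.
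\]
The reversed label has the same total weight.

Clear denominators, take that many copies of each $\varphi$, and pair frontier components with reversed labels. Gluing the spaces $X_x/H_x$ in this pattern gives a finite cover of $M$. Gluing the spaces $X_{x'}/H_{x'}$ gives a finite cover of $M'$. The maps $\varphi$ agree on the edge groups, so they define an isomorphism of the two graphs of groups. Passing to a component shows that $G$ and $G'$ are commensurable.
\end{proof}

\section{Arithmetic pieces and undecidability}\label{sec:arith}

In this section we prove Theorem~\ref{thm:undec}. A quasi-isometry stretches the fibers of a Seifert piece adjacent to an arithmetic piece by a rational number. We use the exponents of five primes in this number as counters. Two ideas come from computer science: forcing moves in a bisimulation game \cite{JaS}, and making each error of a counter machine consume a bounded resource \cite{May}.

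\subsection{The commensurator of a Bianchi group}
Let $\Gamma$ be the principal congruence subgroup of level $2$ in $\mathrm{PSL}_2(\Z[i])$. It is torsion free, and its set of parabolic points is $\mathbb P^1(\Q(i))$. Multiplication by $i$ pairs the twelve classes of primitive vectors modulo $2$. Choose one class from each pair, including that of $(1,0)$. Each parabolic point is then represented by a primitive vector $\xi$ in a chosen class, which is unique up to sign. We call $\xi$ a \emph{left} point if $\xi\equiv(1,0)$ modulo $2$, and a \emph{right} point otherwise.

Put $u_\xi(t)\eta=\eta+2t\det(\xi,\eta)\,\xi$. The stabilizer of $\xi$ in $\Gamma$ is $\{u_\xi(t)\mid t\in\Z[i]\}$. If a matrix $g$ satisfies $g\xi=c\,\xi'$, then
\[
g\,u_\xi(t)\,g^{-1}=u_{\xi'}(\mu t),\qquad\text{where }\mu=\mu(g,\xi)=c^2/\det g.
\]
Any isometry preserving $\mathbb P^1(\Q(i))$ is such a matrix, possibly composed with complex conjugation. Conjugation takes $u_\xi(t)$ to $u_{\bar\xi}(t)$ for real $t$. It preserves everything used below, so we suppress it.

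Let $q_1,\dots,q_5$ be $3,7,11,19,23$, which remain prime in $\Z[i]$. Let $\nu\colon\Q(i)^*\to\Z^5$ record the valuations at these primes. For $m\in\Z^5$ write $q^m=\prod q_j^{m_j}$. Absolute values, positive parts $m^+$ and inequalities between vectors are taken coordinatewise, and $\be_1,\dots,\be_5$ is the standard basis. The \emph{$j$-color} of $\xi$ is $0$ if $q_j$ divides a coordinate of $\xi$, and $1$ otherwise.

\begin{lem}\label{lem:bianchi}
\leavevmode
\begin{enumerate}
\item For $g\in\mathrm{GL}_2(\Q(i))$ there is $D\in\NN^5$ with $|\nu\mu(g,\xi)|\le D$ for all $\xi$. For any choice of signs, there are both left and right points with $\nu\mu(g,\xi)=(\pm D_1,\dots,\pm D_5)$. If $D_j>0$, there is a right point $\xi$ with $\nu\mu(g,\xi)=-D$ whose $j$-color differs from that of its image.
\item Given $\xi$ and $m\in\Z^5$, some $g$ preserves left and right points and has $\mu(g,\xi)=q^m$, while every $\mu(g,\eta)$ equals $q^{m'}$ with $|m'|\le|m|$ and $m'\equiv m$ modulo $2$. For a given $j$ we can prescribe the $j$-color of the image of $\xi$. If $m_j=0$, we can instead require $g$ to preserve all $j$-colors.
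\end{enumerate}
\end{lem}

\begin{proof}
(1) Scale $g$ to have coprime entries in $\Z[i]$, and let $D=\nu(\det g)$. Locally at $q_j$, and in suitable bases, $g=\mathrm{diag}(q_j^{D_j},1)$. Hence $0\le\nu_j(c)\le D_j$, and $\nu\mu=2\nu(c)-D$. We have $\nu_j(c)=D_j$ if $\xi$ is congruent to the first basis vector modulo $q_j^{D_j}$. We have $\nu_j(c)=0$ if $\xi$ is not in the kernel of $g$ modulo $q_j$. These conditions, for different $j$, can be combined with each other and with a condition modulo $2$, because $\mathrm{SL}_2(\Z[i])$ surjects onto $\mathrm{SL}_2$ of every finite quotient ring.

If $D_j>0$, then modulo $q_j$ all lines other than the kernel have the same image. Each $j$-color contains at least two lines. So we can choose a line outside the kernel whose color differs from that of the image.

(2) Choose $\gamma\in\mathrm{SL}_2(\Z[i])$ taking $(1,0)$ to $\xi$, and let
\[
g=\gamma\,\mathrm{diag}\bigl(q^{m^+},q^{(-m)^+}\bigr)\,\gamma^{-1}.
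\]
Then $g\equiv1$ modulo $2$, $\det g=q^{|m|}$ and $\mu(g,\xi)=q^m$. For any $\eta$, the greatest common divisor of the coordinates of $g\eta$ divides $q^{|m|}$. It is therefore an odd positive integer $q^k$ with $0\le k\le|m|$. So $g\eta/q^k$ lies in the same class as $\eta$, and $\mu(g,\eta)=q^{2k-|m|}$.

Composing $g$ with an element of $\Gamma$ keeps these properties, and $\Gamma$ surjects onto $\mathrm{PSL}_2(\Z[i]/q_j)$. Thus we can prescribe the color of the image of $\xi$. If $m_j=0$, we can make $g$ diagonal and invertible modulo $q_j$.
\end{proof}

Suppose that a Seifert fiber is glued to $u_\xi(Nq^a)$ in the source and to $u_{\xi'}(Nq^{a'})$ in the target. We call $a$ and $a'$ \emph{offsets}. If $g$ takes the first fiber to a rational multiple of the second, and $n$ is the valuation of this multiple, then
\begin{equation}\label{eq:offset}
n=\nu\mu(g,\xi)+a-a'.
\end{equation}

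\begin{exmp}
Consider the right-angled ideal octahedron with vertices $\infty$, $0$, $1$, $i$, $1+i$ and $(1+i)/2$. Its reflections are conjugation followed by matrices congruent to $1$ modulo $2$, of determinant $\pm1$. So the orbit of $\infty$ is the set of left points. Let $P_k$ be the right-angled polyhedron formed by the $k$ octahedra with vertex $\infty$ over $[0,k]\times[0,1]$.

Start with the suspension of four points. Fill two of its square regions with the nerves of $P_1$ and $P_9$, gluing along the $4$-cycles at $\infty$, with the suspension vertices as the walls $\mathrm{Re}\,z=0$ and $\mathrm{Re}\,z=k$. Call the result $\Delta$. Filling a third region with the nerve of $P_3$ gives $\Delta'$. We claim that $G_\Delta$ and $G_{\Delta'}$ are quasi-isometric.

The Seifert vertices are black, and the offsets at the prime $3$ are $\{0,2\}$ and $\{0,1,2\}$. Allow the fiber stretches $\pm3^n$ with $n\in\{0,\pm2\}$. Match equal offsets. Match $a'=1$ with $a=2$ if $n=2$, and with $a=0$ otherwise. Use the isometries of Lemma~\ref{lem:bianchi}(2) with $m=n-a+a'$, composed with half-turns at the cusp to obtain both signs. By \eqref{eq:offset}, at every other left point they again give $n\in\{0,\pm2\}$. Their arrows therefore form a bisimulation.

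Thus the proportions $1:9$ and $1:3:9$ of fiber lengths do not distinguish these groups. For non-arithmetic pieces such proportions are among the invariants of \cite{BN2}.
\end{exmp}

\subsection{Manifolds from counter machines}
Fix a two-counter machine. Each of its steps either increments a counter, or branches on whether a counter is zero and decrements it if it is not. It is undecidable whether such a machine halts when started with both counters zero \cite{Min}.

We replace the machine by a nondeterministic \emph{program} acting on $y\in\NN^5$. The program is a finite directed graph whose edges $t\colon s\to s^+$ are \emph{instructions} of two kinds. A \emph{transfer} $j\to l$ requires $y_j\ge1$ and replaces $y$ by $y-\be_j+\be_l$. A \emph{test} of $j$ requires $y_j=0$ and changes nothing.

The counters $y_1,y_2$ are those of the machine, $y_3$ is a reserve, $y_4$ is a clock, and $y_5$ is a penalty. Each step of the machine is preceded by a transfer $3\to4$. An increment becomes a transfer $3\to j$. A branch becomes a choice between a test of $j$ and a transfer $j\to3$. At the halting state $s_H$ we add loops $j\to3$ for $j=1,2,4$. We add a new vertex $s_0$ with loops $j\to3$ for $j=1,2,4,5$. From each of $s_0$ and $s_H$, a test of $1$ followed by a test of $2$ leads to the initial state of the machine.

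\begin{lem}\label{lem:program}
If the machine halts, there is $B$ such that every $(s_0,y)$ with $\sum y_j=B$ begins an infinite run. If the program has any infinite run, the machine halts.
\end{lem}

\begin{proof}
For the first statement, move everything to the reserve, run the machine, and repeat. For the second, note that $\sum y_j$ is constant along a run. So a run cannot stay in the loops at $s_0$ or $s_H$ forever. Because of the clock, it cannot simulate steps of the machine forever without reaching $s_H$. Hence it passes through both tests and later reaches $s_H$, following the machine from zero counters.
\end{proof}

A \emph{bridge} with offsets $a,b\in\{0,\pm1\}^5$ is a finite cover of the principal congruence manifold of level $2q_1\cdots q_5$ with the following cusp groups. At a left point the group is $\{u_\xi(t)\mid t\in Nq^a\Z[i]\}$, and at a right point it is $\{u_\xi(t)\mid t\in Nq^b\Z[i]\}$. By Theorem~\ref{thm:wise} there is one integer $N$ for which bridges exist for all $a$ and $b$. Fix these finitely many manifolds. Their cusps have well-defined $j$-colors.

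\begin{cons}\label{cons:machine}
Step 1: We define finite sets called \emph{layers}, whose elements are called \emph{states}. Write $\mathbb F=\Z/2$. For each vertex $s$ of the program there are layers $S_s=\mathbb F$ and $J_s=\mathbb F^{\mathrm{Out}(s)}$, where $\mathrm{Out}(s)$ is the set of instructions starting at $s$. For an instruction $t$, put $i_t=\be_l$ if $t$ is a transfer $j\to l$, and $i_t=0$ if it is a test. There are layers
\[
U_t=\mathbb F,\qquad Y_t=\mathbb F,\qquad W_t=\{*\}\cup\bigl(\{0,i_t\}\times\mathbb F\bigr).
\]
A test has a further layer $U_t'=\mathbb F\times\{0,1\}$. Finally there is a layer $O$, which is $\mathbb F$ for $M$ and $\{*\}$ for $M'$.

Step 2: The symbol $(\alpha,a,b,\beta)$ denotes a bridge with offsets $a,b$, whose left cusps belong to the state $\alpha$ and whose right cusps belong to $\beta$. We take the bridges in the table below, for every instruction $t\colon s\to s^+$. The free variables range over $h\in\mathbb F$, $\mathbf h\in J_s$, $c\in\{0,1\}$, $\epsilon\in\{0,\pm1\}$ and $b\in\{0,i_t\}$.
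\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l}
\text{left and right layers}&\text{bridges}\\ \hline
O,\ S_{s_0}&(h,0,0,h)\text{ in }M;\quad(*,0,0,h)\text{ in }M'\\
S_s,\ J_s&(\sum_{r}\mathbf h_r,0,0,\mathbf h)\\
J_s,\ U_t&(\mathbf h,0,0,\mathbf h_t)\\
U_t,\ Y_t\quad(\text{transfer }j\to l)&(0,0,0,0),\quad(h,\epsilon\be_j,0,1)\\
U_t,\ U_t'\quad(\text{test of }j)&\text{one gate for each }h\\
U_t',\ Y_t\quad(\text{test of }j)&((h,0),0,\be_5,h),\quad((h,c),\epsilon\be_j,0,h)\\
Y_t,\ W_t&(0,0,0,(b,h)),\quad(1,0,0,*)\\
W_t,\ S_{s^+}&((b,h),0,b,h),\quad(*,0,b,h)
\end{array}
\]
The \emph{gate} for $h$ is a bridge with zero offsets. Its left cusps belong to $h$, and its right cusps of $j$-color $c$ belong to $(h,c)$.

Step 3: For each state take $\Sigma\times S^1$, where $\Sigma$ has genus one. It has one boundary component for each cusp that belongs to the state, and one more. Glue each of these cusps to its torus by an orientation-reversing map. We require the oriented fiber to go to $u_\xi(Nq^a)$, where $a$ is the offset at that cusp.

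Step 4: Number the layers $1,2,\dots$, in the same way for $M$ and $M'$. The $\ell$-th \emph{tag} is a chain of $\ell$ copies of the product of a twice-holed torus with $S^1$, closed off at one end by a figure-eight knot exterior. Attach a copy of it, always in the same way, to the remaining torus of each state in layer $\ell$. All gluings between Seifert pieces exchange base and fiber.
\end{cons}

We discard the part of the program that cannot be reached from $s_0$. Every state has a bridge to each adjacent layer, and the two states of $S_{s_0}$ are joined through a state $*$. So $M$ and $M'$ are connected. They are closed, they satisfy Standing Assumptions, and they are computable from the machine.

A \emph{position} is a triple $(\alpha,\alpha',n)$, where $\alpha$ and $\alpha'$ are states of $M$ and $M'$ in the same layer and $n\in\Z^5$. It is \emph{split} if $\alpha\ne\alpha'$. The layer $O$ forces split positions to occur, and a split position then travels through the layers as a run of the program.

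\begin{prop}\label{prop:halts}
If $G$ and $G'$ are quasi-isometric, then the machine halts.
\end{prop}

\begin{proof}
Let $f$ be a quasi-isometry. The figure-eight knot group is not commensurable with $\Gamma$. So $f_*$ takes bridges to bridges and states to states, and the lengths of the tags force it to preserve layers. Each vertex of $T$ over a state thus has a position, in which $n$ is the valuation of the fiber stretch. By the proof of Proposition~\ref{prop:nec}, these vectors $n$ are bounded.

From such a vertex we may cross a bridge of our choice, in $T$ or in $T'$. The map $f_*$ determines the bridge crossed in the other tree. Let $a,a'$ be the two offsets at the near end and $b,b'$ those at the far end. By \eqref{eq:offset}, the vector $D$ of Lemma~\ref{lem:bianchi}(1) satisfies $D\ge|n-a+a'|$. Choosing signs in that lemma, we can reach a position at the far end with
\begin{equation}\label{eq:attack}
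|n_{\mathrm{new}}|=D+|b-b'|\ge|n-a+a'|+|b-b'|.
\end{equation}

Start in layer $O$, at states $(h,*)$, and cross $(*,0,0,h+1)$ in $T'$. We reach a split position in $S_{s_0}$. Put $y=0$.

Suppose inductively that we are at a split position in $S_s$ with $|n|\ge y$. Cross to $J_s$. The two states there differ in some coordinate $t$. Cross to $U_t$, where the position is split and still $|n|\ge y$.

If $t$ is a transfer $j\to l$, cross $(0,0,0,0)$ in the tree whose state is $0$. The other bridge is some $(1,\epsilon\be_j,0,1)$. We reach a split position in $Y_t$ with $|n|\ge(y-\be_j)^+$.

If $t$ is a test of $j$ and $y_j=0$, cross to $U_t'$ and then to $Y_t$. The position stays split, and only the $j$-th coordinate of $|n|$ can drop, so $|n|\ge y$. If $y_j>0$, then $D_j>0$ at the gate. By Lemma~\ref{lem:bianchi}(1) we can leave it with different colors. Now cross $((h,0),0,\be_5,h)$ in the tree with color $0$. The other bridge has offsets $\epsilon\be_j$ and $0$. We reach a split position in $Y_t$ with $|n|\ge y-\be_j+\be_5$.

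From $Y_t$ cross to $W_t$, where the states are $*$ and some $(b,h)$. From $*$ cross $(*,0,i_t-b,h+1)$. The other bridge must be $((b,h),0,b,h)$. By \eqref{eq:attack} we gain $i_t$ and arrive at a split position in $S_{s^+}$.

We obtain an infinite path in the program, along which a bounded vector $y$ changes as follows. A transfer replaces $y$ by $(y-\be_j)^++\be_l$. A test leaves $y$ fixed if $y_j=0$, and replaces it by $y-\be_j+\be_5$ otherwise. The sum $\sum y_j$ never decreases, and it increases at every transfer with $y_j=0$. So eventually all transfers are legal. The path must then leave $s_0$, and it never returns. From then on $y_5$ never decreases, and it increases at every test with $y_j>0$. So eventually all tests are legal too. Lemma~\ref{lem:program} shows that the machine halts.
\end{proof}

\begin{prop}\label{prop:qi}
If the machine halts, then $T$ and $T'$ are bisimilar.
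\end{prop}

\begin{proof}
Take $B$ from Lemma~\ref{lem:program}. Below, $y$ always denotes a vector in $\NN^5$ with sum $B$. Call $(s,y)$ \emph{good} if it begins an infinite run. Call $(t,y)$ \emph{good} if some infinite run begins by applying $t$ to $y$. Let $d_t=\be_j$ for a transfer $j\to l$, and $d_t=0$ for a test. Let $\mathcal S$ be the finite set consisting of the following positions:
\begin{itemize}
\item[(a)] equal states, or any states in $O$, with $|n|\le y$ for some $y$;
\item[(b)] states $(h,0)$ and $(h,1)$ in $U_t'$, for a test of $j$, with $|n|\le y$ and $y_j\ge1$;
\item[(c)] split positions in $S_s$, with $|n|\le y$ and $(s,y)$ good;
\item[(d)] states $(b,0)$ and $(b,1)$ in $W_t$, with $|n|\le y$ and $(s^+,y)$ good;
\item[(e)] for $(t,y)$ good and $|n|\le y$: states in $J_s$ that differ exactly in coordinate $t$, split positions in $U_t$, and states $(0,c)$ and $(1,c)$ in $U_t'$;
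\item[(f)] for $(t,y)$ good and $|n|\le y-d_t$: split positions in $Y_t$, and states $*$ and $(b,h)$ in $W_t$.
\end{itemize}
The two states may occur in either order.

Consider a position in $\mathcal S$ and a cusp of a bridge at one of its states. We will choose an \emph{answer}, which is a bridge at the other state leading to the same layer. We then map one bridge to the other by Lemma~\ref{lem:bianchi}(2) with $m=n-a+a'$, or by the inverse of such a map if the given cusp lies in $M'$. By \eqref{eq:offset}, the positions produced at all cusps satisfy
\[
|n_{\mathrm{new}}|\le|m|+|a-a'|\ \text{ at the near end},\qquad|n_{\mathrm{new}}|\le|m|+|b-b'|\ \text{ at the far end}.
\]
We always arrange that $a=a'$ or that $a-a'=\mathrm{sign}(n_j)\be_j$. In the second case we call the answer \emph{lowering}; then $|m|=(|n|-\be_j)^+$. In both cases $|n_{\mathrm{new}}|\le|n|$ at the near end. We must check that all positions produced lie in $\mathcal S$.

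\emph{Gates.} The answer is unique. In case (e) we have $y_j=0$, so $n_j=0$. We preserve $j$-colors and stay in (e). In case (a) with $n_j=0$ we do the same and stay in (a). In case (a) with $n_j\ne0$, and in case (b), all positions produced lie in (a) or (b). Here, if the gate is entered from the right, we prescribe the color of the image cusp so that it belongs to the given state.

For every other bridge the states at the near end do not change. So only the far end needs checking.

\emph{Case (a).} Answer with the same bridge and stay in (a). Between $O$ and $S_{s_0}$ any answer works, from (a) or from (c), since every $(s_0,y)$ is good.

\emph{Case (b).} Answer a bridge with offsets $\epsilon\be_j$ and $0$ by one with the same offsets. Give a lowering answer to $((h,0),0,\be_5,h)$. The far end has equal states and $|n_{\mathrm{new}}|\le y$ or $|n_{\mathrm{new}}|\le y-\be_j+\be_5$. It lies in (a).

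\emph{Case (c).} Toward $J_s$, choose $t$ with $(t,y)$ good and change the $t$-th coordinate. This gives (e). Toward a layer $W_t$, answer a bridge to $*$ by the bridge to $*$ with the same offsets, which gives (a). Answer a bridge to $(b,h)$ by the one to $(b,h+1)$, which gives (d).

\emph{Case (d).} The answers are unique and the offsets agree. We reach (a) on the left and (c) on the right.

\emph{Case (e).} From $J_s$ the answers are unique. They lead to (c) in $S_s$, to (e) in $U_t$, and to (a) in the other layers. From $U_t$ toward $J_s$, change the $t$-th coordinate and stay in (e). From $U_t'$ toward $Y_t$, use the same bridge with $h$ changed, which gives (f). For a transfer, consider the bridges from $U_t$ toward $Y_t$. Answer $(h,\epsilon\be_j,0,1)$ by changing $h$, which gives (a). Give a lowering answer to $(0,0,0,0)$. This gives (f), because $y_j\ge1$.

\emph{Case (f).} Between $Y_t$ and $W_t$ any answer stays in (f). From $W_t$ toward $S_{s^+}$, any answer has $|n_{\mathrm{new}}|\le y-d_t+i_t$ and gives (a) or (c). From $Y_t$ toward $U_t'$, use the same bridge with $h$ changed, which gives (e). For a transfer, consider the bridges from $Y_t$ toward $U_t$. The state $0$ has only the bridge $(0,0,0,0)$. So for any answer the near offsets agree and the far offsets differ by at most $\be_j$. Then $|n_{\mathrm{new}}|\le y$, which gives (a) or (e).

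Let $\RR$ contain all translates of the arrows of the chosen isometries, copied across the plane vertices and closed under reversal. For each position in $\mathcal S$, add arrows on the tags. On the first torus use the map that multiplies the fiber of the state by $q^n$ and fixes the fiber of the tag. On the other tori use the identity.

There are finitely many orbits, since $\mathcal S$ is finite. Condition (B1) holds by construction. At a state vertex, every arrow of $\RR$ defines a position in $\mathcal S$, and the answers provide a full set with the same fiber stretch. Fullness at the tag vertices is clear. All arrows preserve the orientations of the tori and of the fibers, so they are positive. Hence (B3) holds and $\RR$ is a bisimulation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
By Propositions~\ref{prop:halts} and~\ref{prop:qi} and Theorem~\ref{thm:main}, the manifolds of Construction~\ref{cons:machine} have quasi-isometric fundamental groups exactly when the machine halts.
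\end{proof}

\begin{thebibliography}{MSSW}

\bibitem[BDM]{BDM} J.~Behrstock, C.~Dru\c{t}u and L.~Mosher, \emph{Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity}, Math. Ann. 344 (2009).

\bibitem[BN1]{BN1} J.~Behrstock and W.~Neumann, \emph{Quasi-isometric classification of graph manifold groups}, Duke Math. J. 141 (2008).

\bibitem[BN2]{BN2} J.~Behrstock and W.~Neumann, \emph{Quasi-isometric classification of non-geometric 3-manifold groups}, J. Reine Angew. Math. 669 (2012).

\bibitem[BKM]{BKM} M.~Bonk, B.~Kleiner and S.~Merenkov, \emph{Rigidity of Schottky sets}, Amer. J. Math. 131 (2009).

\bibitem[Bo1]{Bow1} B.~Bowditch, \emph{Boundaries of geometrically finite groups}, Math. Z. 230 (1999).

\bibitem[Bo2]{Bow2} B.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem[CMc]{CMc} R.~Canary and D.~McCullough, \emph{Homotopy equivalences of 3-manifolds and deformation theory of Kleinian groups}, Mem. Amer. Math. Soc. 172 (2004).

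\bibitem[CM]{CM} C.~Cashen and A.~Martin, \emph{Quasi-isometries between groups with two-ended splittings}, Math. Proc. Cambridge Philos. Soc. 162 (2017).

\bibitem[Da]{Dah} F.~Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003).

\bibitem[DT]{DT} P.~Dani and A.~Thomas, \emph{Bowditch's JSJ tree and the quasi-isometry classification of certain Coxeter groups}, J. Topol. 10 (2017).

\bibitem[DO]{DO} M.~Davis and B.~Okun, \emph{Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. 5 (2001).

\bibitem[Dr]{Dr} C.~Droms, \emph{A complex for right-angled Coxeter groups}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem[Ed]{Ed} A.~Edletzberger, \emph{Quasi-isometries for certain right-angled Coxeter groups}, arXiv:2112.10463.

\bibitem[Fr]{Fr} R.~Frigerio, \emph{Commensurability of hyperbolic manifolds with geodesic boundary}, Geom. Dedicata 118 (2006).

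\bibitem[Gr]{Gr} B.~Groff, \emph{Quasi-isometries, boundaries and JSJ-decompositions of relatively hyperbolic groups}, J. Topol. Anal. 5 (2013).

\bibitem[HLe]{HL} P.~Ha\"issinsky and C.~Lecuire, \emph{Quasi-isometric rigidity of three-manifold groups}, arXiv:2005.06813.

\bibitem[HLu]{HLuo} P.~Ha\"issinsky and Y.~Luo, \emph{Quasisymmetric universality, quasi-isometric classification and topological rigidity of Kleinian groups}, arXiv:2608.12287.

\bibitem[HaH]{HH} M.~Haulmark and G.~C.~Hruska, \emph{On canonical splittings of relatively hyperbolic groups}, arXiv:1912.00886.

\bibitem[HNT]{HNT} M.~Haulmark, H.~T.~Nguyen and H.~C.~Tran, \emph{On the relative hyperbolicity and manifold structure of certain right-angled Coxeter groups}, arXiv:1708.07818.

\bibitem[HeH]{HeH} B.~B.~Healy and G.~C.~Hruska, \emph{Cusped spaces and quasi-isometries of relatively hyperbolic groups}, arXiv:2010.09876.

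\bibitem[JSh]{JS} W.~Jaco and P.~Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 21 (1979).

\bibitem[JSr]{JaS} P.~Jan\v{c}ar and J.~Srba, \emph{Undecidability of bisimilarity by Defender's forcing}, J. ACM 55 (2008).

\bibitem[Jo]{Jo} K.~Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem[KL]{KL} M.~Kapovich and B.~Leeb, \emph{Quasi-isometries preserve the geometric decomposition of Haken manifolds}, Invent. Math. 128 (1997).

\bibitem[Ku]{Ku} G.~Kuperberg, \emph{Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization}, Pacific J. Math. 301 (2019).

\bibitem[Le]{Le} F.~T.~Leighton, \emph{Finite common coverings of graphs}, J. Combin. Theory Ser. B 33 (1982).

\bibitem[MSSW]{MSSW} A.~Margolis, S.~Shepherd, E.~Stark and D.~Woodhouse, \emph{Graphically discrete groups and rigidity}, arXiv:2303.04843.

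\bibitem[Mat]{Mat} S.~Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd ed., Springer, 2007.

\bibitem[May]{May} R.~Mayr, \emph{Undecidable problems in unreliable computations}, Theoret. Comput. Sci. 297 (2003).

\bibitem[Me]{Mey} R.~Meyerhoff, \emph{The cusped hyperbolic 3-orbifold of minimum volume}, Bull. Amer. Math. Soc. 13 (1985).

\bibitem[Mi]{Min} M.~Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem[NT]{NT} H.~T.~Nguyen and H.~C.~Tran, \emph{On the coarse geometry of certain right-angled Coxeter groups}, arXiv:1712.01079.

\bibitem[PW]{PW} P.~Papasoglu and K.~Whyte, \emph{Quasi-isometries between groups with infinitely many ends}, Comment. Math. Helv. 77 (2002).

\bibitem[Sc]{Sch} R.~Schwartz, \emph{The quasi-isometry classification of rank one lattices}, Publ. Math. IH\'ES 82 (1995).

\bibitem[SW]{SW} S.~Shepherd and D.~Woodhouse, \emph{Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups}, J. Reine Angew. Math. 782 (2022).

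\bibitem[Wh]{Wh} K.~Whyte, \emph{Amenability, bi-Lipschitz equivalence, and the von Neumann conjecture}, Duke Math. J. 99 (1999).

\bibitem[Wi]{Wi} D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\end{thebibliography}
\end{document}
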